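\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,url}
\usepackage{hyperref}

\title{The Devinatz-Hopkins Spectral Sequence in the Stable Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremm}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\LC}{LC}
\newcommand{\rH}{\mathrm H}
\newcommand{\rB}{\mathrm B}
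\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\Sn}{\mathbb S_n}
\newcommand{\Gn}{\mathbb G_n}
\newcommand{\sO}{\mathcal O}
\newcommand{\mB}{\mathcal B}
\newcommand{\mM}{\mathcal M}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sQ}{\mathscr Q}

\begin{document}

\begin{abstract}
We determine the cohomology of the Morava stabilizer group $\Gn$ with coefficients in $\pi_*(E_n)/p$ in cohomological degrees at most $n/3-3$, at every prime and in every internal degree. It is the tensor product of the Adams-Novikov $E_2$ page of the Moore spectrum with a factor that does not depend on $n$. This proves the Chromatic Vanishing Conjecture in that range. We deduce that a map of finite $p$-local spectra is null once it vanishes on $K(n)$-local homotopy groups for infinitely many $n$. The geometric input is a Lefschetz theorem for the moduli stack of $p$-divisible groups.
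\end{abstract}

\maketitle

The Devinatz-Hopkins Theorem \cite{DH} identifies the $K(n)$-local sphere with the continuous homotopy fixed points of the Morava stabilizer group on the Lubin-Tate spectrum, and so provides a spectral sequence
\begin{equation}\label{DHSS}
E_2^{s,t}=\rH^s(\Gn;\pi_t(E_n))\Rightarrow \pi_{t-s}(L_{K(n)}S).
\end{equation}
Gregoric \cite{Gre} showed that this is the descent spectral sequence of the formal spectral stack $\Spf(E_n)/\Gn$. One would like to use such a geometric description to find out what the second page is. Complete calculations have so far been confined to heights $n\le 2$.

We compute the second page in a range that grows linearly with the height. Write $\kappa=\F_{p^n}$ and $W=W(\kappa)$. Let $E_n$ be the Lubin-Tate spectrum of the Honda formal group over $\kappa$, let $\Sn$ be the automorphism group of that formal group, and let $\Gn=\Sn\rtimes\mathrm{Gal}(\kappa/\F_p)$. Cohomology of profinite groups is always continuous. The main results are the following.

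\begin{theoremm}
Let $p$ be any prime.
\begin{enumerate}
\item If $n\ge 3s+9$, then for every $t\in\Z$ the product map
$$
\bigoplus_{a+b=s}\Ext^{a,t}_{\MU_*\MU}(\MU_*,\MU_*/p)\otimes_{\F_p}\rH^b(\Gn;\kappa)\to \rH^s(\Gn;\pi_t(E_n)/p)
$$
is an isomorphism. The spaces $\rH^b(\Gn;\kappa)$ occurring here have the same dimension as $\rH^b(\GL_k(\Z_p);\F_p)$ for $k\gg0$.
\item If $n\ge 3s+9$, then $\rH^s(\Gn;W)\to\rH^s(\Gn;\pi_0(E_n))$ is an isomorphism.
\item Let $f:X\to Y$ be a map of finite $p$-local spectra which is not null. Then there is an integer $i$ such that $\pi_i(L_{K(n)}X)\to\pi_i(L_{K(n)}Y)$ is nonzero for all sufficiently large $n$.
\end{enumerate}
\end{theoremm}

Part (2) is the Chromatic Vanishing Conjecture, see \cite{BGH}, in the stated range. That conjecture is known at heights at most two. Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} proved it at all heights up to bounded torsion, using Faltings' isomorphism \cite{Fal} between the Lubin-Tate and Drinfeld towers. The idea of approaching \eqref{DHSS} through $\sO^+$-cohomology on the Drinfeld side is theirs. Analogues of Faltings' isomorphism in characteristic $p$ have since been used to study chromatic splitting in coheight one \cite{Coheight}, and to prove that the groups $\rH^s(\Gn;\pi_t(E_n)/p)$ are finite \cite{OAI}. Those results do not determine these groups, and our proofs do not depend on them.

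Part (3) is Freyd's generating hypothesis with $K(n)$-local homotopy groups in place of ordinary ones. Devinatz and Hopkins proposed a chromatic approach to the generating hypothesis for maps into the sphere, and Devinatz \cite{Dev} carried it out at height one. In the negative direction, Barthel \cite{Bar} disproved the analogue inside a single $K(n)$-local category, and Ma and Xu \cite{MX} disproved the analogue for comodules. Part (3) says that the hypothesis holds, for arbitrary targets, once the height is allowed to grow. It does not settle Freyd's original conjecture, since the classes that we construct need not come from $\pi_*(X)$.

Our approach is to factor the map from the Lubin-Tate quotient to the moduli of formal groups as
$$
\Spf(\pi_0(E_n))/\Sn\to\mM_{\mathrm{BT}}\to\mM_{\mathrm{FG}},
$$
where $\mM_{\mathrm{BT}}$ classifies one-dimensional $p$-divisible groups of height $n$. For the purposes of \cite{Gre} the last two stacks are interchangeable. We exploit their difference away from the closed point of $\mM_{\mathrm{BT}}$. The fibers of the second map are classifying stacks, which are controlled by homological stability for general linear groups. The main work goes into the first map. Theorem \ref{Lefschetz} says that modulo $p$ it preserves the cohomology of every vector bundle in degrees at most $n-3$. The reason is that the generic fiber of $\mM_{\mathrm{BT}}$ is $\bP^{n-1}/\GL_n(\Z_p)$, and the linear subspaces which have to be removed from it move in $p$-adic families of dimension at least $n-1$. Part (3) combines the resulting computation with the Segal conjecture.

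\section{Background on the moduli of $p$-divisible groups}

We assume that $n\ge2$. We write $\LC$ for locally constant functions.

\subsection{The Lubin-Tate atlas}
Let $A=\pi_0(E_n)=W[\![u_1,\dots,u_{n-1}]\!]$, with maximal ideal $\mathfrak n$. Put $\bar A=A/p$ and $I=\mathfrak n\bar A$. The coordinates are chosen so that $(u_1,\dots,u_m)\subseteq\bar A$ cuts out the locus where the formal group has height greater than $m$. Let $\mathbb H$ be the $p$-divisible group over $\Spec(A)$ obtained from the universal deformation.

For a $W$-algebra $R$ in which $p$ is nilpotent, $\mM_{\mathrm{BT}}(R)$ denotes the groupoid of $p$-divisible groups over $R$ of height $n$ and dimension one. We regard $\Spec(A)$ as the functor $R\mapsto\Hom_W(A,R)$ on such algebras, with no continuity condition. Then $\mathbb H$ defines a map $\Spec(A)\to\mM_{\mathrm{BT}}$.

\begin{lemma}\label{atlas}
For every $H\in\mM_{\mathrm{BT}}(R)$, we have $\Spec(R)\times_{\mM_{\mathrm{BT}}}\Spec(A)=\Spec(R')$ with $R'$ faithfully flat over $R$. If $pR=0$, then the relative Frobenius of $R\to R'$ is an isomorphism.
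\end{lemma}

\begin{proof}
We have $R'=\varinjlim R'_r$, where the $R\otimes_WA$-algebra $R'_r$ classifies isomorphisms $H[p^r]\simeq\mathbb H[p^r]$. The stack of $r$-truncated Barsotti-Tate groups is algebraic and of finite type \cite{Wed}, and $\mathbb H[p^r]$ is a versal deformation \cite[4.4 and 4.8]{Ill}. By Artin approximation, $A/p^e$ is therefore a completed local ring of a smooth chart of this stack over $W/p^e$. By excellence and Popescu's theorem, $R'_r$ is a filtered colimit of smooth $R$-algebras. The same then holds for $R'$, which is thus flat. Over an algebraically closed field, a point of $\mM_{\mathrm{BT}}$ is determined by the height of its formal group, and all heights $1,\dots,n$ occur on $\Spec(\bar A)$. Hence $R'$ is faithfully flat.

Suppose that $pR=0$. Since the $u_i$ form a $p$-basis, $\Omega^1_{\bar A/\kappa}$ is free on the $du_i$. The Kodaira-Spencer map of $\mathbb H$ is a map of free $\bar A$-modules of rank $n-1$. It is invertible at the closed point, and so it is invertible. Together with the rigidity of homomorphisms of $p$-divisible groups along nilpotent thickenings, this shows that $R\to R'$ is formally unramified. The Cartier isomorphism, which passes to filtered colimits of smooth algebras, identifies the Frobenius twist of $R'$ with the kernel of $d:R'\to\Omega^1_{R'/R}=0$.
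\end{proof}

Let $A^\bullet$ be the cosimplicial $p$-complete ring representing the \v{C}ech nerve of $\Spec(A)\to\mM_{\mathrm{BT}}$, and put $\bar A^\bullet=A^\bullet/p$. Each $A^q$ is $p$-torsion-free. We write $\mB$ and $\mM$ for the fibers of $\mM_{\mathrm{BT}}$ and $\mM_{\mathrm{FG}}$ over $\kappa$. For a $\kappa$-algebra $\Lambda$, a quasi-coherent sheaf $\sF$ on the base-change $\mB_\Lambda$ is a Cartesian cosimplicial module $F^\bullet$ over $\bar A^\bullet\otimes_\kappa\Lambda$, and its cohomology is the cohomology of $F^\bullet$. The ideal $I$ is pulled back from $\mM$, so it defines a sheaf of ideals on $\mB$.

The next Lemma is the classical form of the identification of a \v{C}ech nerve with a bar construction in \cite{Gre}.

\begin{lemma}\label{completion}
We have $A^\bullet/\mathfrak n^N\simeq\LC(\Sn^\bullet,A/\mathfrak n^N)$. For a vector bundle $\sF$ on $\mB$, there is a fiber sequence
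$$
\mathrm R\varprojlim_N\RG(\mB;I^N\sF)\to\RG(\mB;\sF)\to\RG(\Sn;F^0).
$$
\end{lemma}

\begin{proof}
The action of $\Sn$ gives a map $A^q/\mathfrak n^N\to\LC(\Sn^q,A/\mathfrak n^N)$ of flat $A/\mathfrak n^N$-modules. It is an isomorphism modulo $\mathfrak n$, because the automorphism group scheme of the Honda formal group over $\kappa$ is the profinite group $\Sn$. Hence it is an isomorphism. It follows that $\RG(\mB;\sF/I^N\sF)\simeq\RG(\Sn;F^0/I^NF^0)$, and we pass to the limit.
\end{proof}

\subsection{The generic fiber}
Let $C=\mathbf C_p$, with ring of integers $O\supseteq W$ and maximal ideal $\mathfrak m$. Fix compatible rational powers of $p$ and compatible $p$-power roots of unity $\zeta_{p^e}$. Almost mathematics refers to $(O,\mathfrak m)$. We work on the v-site of perfectoid spaces over $C$, see \cite{ECD}. The sheaf $\sO^\circ$ of power-bounded functions is almost equal to $\sO^+$, and its higher cohomology on affinoid perfectoids is almost zero.

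Put $\Gamma=\GL_n(\Z_p)$, and let $\Gamma_r\subseteq\Gamma$ be the kernel of reduction modulo $p^r$. Let $\bP$ be the adic projective space of rank one quotients of $\sO^n$ over $C$. Drinfeld's space $\Omega\subseteq\bP$ is the complement of the $\Q_p$-rational hyperplanes. All quotients are stack quotients.

Define v-sheaves $X^q$ by $X^q(R,R^+)=\Hom_W(A^q,R^\circ)$. On $X^0$ we have the rank $n$ local system $\mathbb L=T_p(\mathbb H^\vee)$ and the Hodge-Tate sequence
\begin{equation}\label{HT}
0\to\Lie(\mathbb H^\vee)\otimes\sO\to\mathbb L\otimes\sO\to\omega_{\mathbb H}\otimes\sO\to0,
\end{equation}
in which we have trivialized the Tate twist. It defines a map $X^0\to\bP/\Gamma$.

Choose one of the $q+1$ maps $A\to A^q$, and put $T_i=1+u_i$. Let $A^q_\infty$ be the $p$-completion of $A^q\otimes_{W[T^{\pm1}]}O[T^{\pm1/p^\infty}]$. By Lemma \ref{atlas}, the relative Frobenius of $\kappa[T^{\pm1}]\to\bar A^q$ is an isomorphism. Thus $A^q_\infty/p$ is the tensor product of a perfect $\kappa$-algebra with $O/p$, and $A^q_\infty$ is perfectoid. Extracting roots of the $T_i$ therefore defines a torsor $X^q_\infty\to X^q$ under $\Delta=\Z_p^{n-1}$, whose total space is affinoid perfectoid with ring of functions $A_\infty^q[1/p]$. In particular, $X^q$ is quasi-compact.

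\begin{prop}\label{generic}
The map $X^0\to\bP/\Gamma$ is a v-cover with \v{C}ech nerve $X^\bullet$. A rank one point of $X^0$ lies over $\Omega/\Gamma$ if and only if $|u_i|<1$ there for all $i$.
\end{prop}

\begin{proof}
By Scholze and Weinstein \cite[Theorem B]{SW}, for a complete algebraically closed field $C'\supseteq C$ the Hodge-Tate sequence gives an equivalence between $p$-divisible groups over $\sO_{C'}$ and pairs consisting of a finite free $\Z_p$-module and a subspace of its extension of scalars to $C'$.

Hence every $C'$-point of $\bP$ comes from a $p$-divisible group over $\sO_{C'}$. By Lemma \ref{atlas}, it lifts to $X^0$ after enlarging $C'$, since a nonzero Banach algebra has a point. Neither $X^0(R,R^+)$ nor $\bP(R,R^+)$ depends on $R^+$, so points of higher rank lift as well. A quasi-compact map which is surjective on points is a v-cover \cite[Lemma 12.11]{ECD}.

It suffices to check that $X^1\to X^0\times_{\bP/\Gamma}X^0$ is bijective on the spaces $\Spa(R,R^+)$ with $R^+=\prod_{j\in J}C_j^+$, $R=R^+[1/p]$ and all $C_j$ algebraically closed, as these v-cover every affinoid perfectoid. On such a space $\Z_p$-local systems are trivial, and $\underline\Gamma$ has the sections $\mathrm{Cont}(\beta J,\Gamma)=\Gamma^J$. Moreover $R^\circ=\prod_j\sO_{C_j}$, and $\bP(R)$ injects into $\prod_j\bP(C_j)$. So both sides are the products of their values on the $C_j$, where the claim is the full faithfulness above.

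Finally, by the same equivalence, a nonzero vector of $T_p(H^\vee)$ which maps to zero in $\omega_H\otimes C'$ is the same as a nonzero homomorphism $H\to\Q_p/\Z_p$. One exists precisely when the special fiber of $H$ is not connected, that is, when some $u_i$ is a unit.
\end{proof}

\begin{remark}\label{Faltings}
By Lemma \ref{completion}, the part of $X^\bullet$ over $\Omega/\Gamma$ is the bar construction for the action of $\Sn$ on the generic fiber of $\Spf(A)$. So $\Omega/\Gamma$ is the quotient of that generic fiber by $\Sn$. This is Faltings' isomorphism.
\end{remark}

\subsection{Vector bundles on the generic fiber}
From now on $\varpi$ denotes a power $p^\epsilon$ with $\epsilon\in(0,1]$ rational, and $\delta$ denotes a positive rational number. A vector bundle $\sF$ on $\mB_{O/\varpi}$ gives the sheaves $F^q\otimes\sO^\circ/\varpi$ on the $X^q$. They descend to a sheaf $\sE$ on $\bP/\Gamma$. As the ring $\bar A\otimes_\kappa O/\varpi$ is local, $\sE$ becomes a finite free $\sO^\circ/\varpi$-module on $X^0$.

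\begin{lemma}\label{toric}
The cosimplicial module $\sG^b=\rH^b(X^\bullet;\sE)$ is almost Cartesian, and $\sF\to\sG^0$ is almost injective. Let $\sQ$ be one of the $\sG^b$, or $\sG^0/\sF$. Then $\sQ$ and $\sQ/p^\delta\sQ$ are almost flat over $\bar A^\bullet$, and $p^\delta\sQ$ has a finite filtration whose graded pieces are almost isomorphic to vector bundles on stacks of the form $\mB_{O/\varpi'}$.
\end{lemma}

\begin{proof}
This is the toric computation of \cite[Lemma 5.5]{Sch}. Descent along $X^q_\infty\to X^q$ gives an almost isomorphism
$$
\rH^b(X^q;\sE)\approx F^q\otimes_{O/\varpi}\bigoplus_\chi\rH^b(\Delta;O/\varpi(\chi)),
$$
where $\chi$ runs over the characters of $\Delta$ of finite order. This holds for each of the $q+1$ choices of coordinates, so $\sG^b$ is almost Cartesian. For $b=0$, the summand of the trivial character is $F^q$. If $\chi$ has order $p^e>1$, then $\rH^b(\Delta;O/\varpi(\chi))$ is a finite sum of copies of $O/(\varpi,\zeta_{p^e}-1)$. Consequently
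$$
Q^0\approx\bar A\otimes_\kappa\bigoplus_iO/p^{c_i},
$$
where only finitely many of the rational numbers $c_i$ exceed any given $\delta$. This gives the flatness claims.

It remains to treat $\mathscr N=p^c\sQ/p^{c+\gamma}\sQ$, when $c\ge\delta$, $c+\gamma\le1$, and no $c_i$ lies strictly between $c$ and $c+\gamma$. Then $N^0$ is almost isomorphic to a finite free $\bar A\otimes O/p^\gamma$-module. The descent datum is a matrix of almost elements, that is, of $O$-linear maps $\phi:\mathfrak m\to\bar A^1\otimes_\kappa O/p^\gamma$. Looking at coordinates in a $\kappa$-basis of $\bar A^1$, we see that $\phi(p^{\gamma/2})=p^{\gamma/2}y$ for some $y$, and that $\phi$ is multiplication by $y$ modulo $p^{\gamma/2}$. The rings $\bar A^q\otimes O/p^{\gamma/2}$ have no nonzero elements killed by $\mathfrak m$, so the resulting matrix is an actual descent datum. Hence $\mathscr N/p^{\gamma/2}\mathscr N\approx p^{\gamma/2}\mathscr N$ is almost isomorphic to a vector bundle on $\mB_{O/p^{\gamma/2}}$.
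\end{proof}

\section{A Lefschetz theorem}

\begin{definition}
An inverse system $\{M_i\}$ of $O$-modules is \textit{negligible} if for every $i$ and every $\delta>0$ there is an $i'\ge i$ such that $p^\delta$ kills the image of $M_{i'}\to M_i$.
\end{definition}

Negligible systems are closed under subquotients and extensions, and the notion depends only on the almost isomorphism class. For a negligible tower, both $\varprojlim$ and $\varprojlim^1$ are almost zero.

In the next two Subsections, $\sE$ is any sheaf of $\sO^\circ/\varpi$-modules on $\bP/\Gamma$ which is v-locally free of finite rank. For $\Gamma$-stable open subsets $U\subseteq U'\subseteq\bP$ and an open subgroup $\Gamma'\subseteq\Gamma$, we abbreviate the relative cohomology $\rH^j(U'/\Gamma',U/\Gamma';\sE)$ to $\rH^j_{\Gamma'}(U',U)$.

\subsection{Vanishing of corestrictions}

\begin{lemma}\label{smooth}
Let $U\subseteq\bP$ be a $\Gamma$-stable quasi-compact open subset. For every $\delta>0$, some open subgroup of $\Gamma$ acts trivially on $p^\delta\rH^*(U;\sE)$.
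\end{lemma}

\begin{proof}
We may lose a bounded number of factors $p^\delta$ along the way. Let $\mathbf K_r=\{|g-1|\le|p^r|\}$, an affinoid subgroup of the analytic group $\GL_n$. By quasi-compactness, it preserves $U$ for large $r$. Let $a,b:\mathbf K_r\times U\to U$ be the action and the projection, and put $\sH=\mathscr Hom(a^*\sE,b^*\sE)$. The restriction maps
$$
\varinjlim_r\rH^0(\mathbf K_r\times U;\sH)\to\rH^0(\{1\}\times U;\sH)\leftarrow\varinjlim_r\rH^0(\underline{\Gamma_r}\times U;\sH)
$$
are almost isomorphisms. Indeed, by descent it is enough to check this on an affinoid perfectoid over which $\sH$ is free. There it says that $\sO^+$ of a decreasing intersection of rational subsets is the completed colimit of their rings $\sO^+$. So for some $r$ there is a map $\theta:a^*\sE\to b^*\sE$ on $\mathbf K_r\times U$, whose restriction to $\underline{\Gamma_r}\times U$ is $p^\delta$ times the equivariant structure. For $z\in\rH^i(U;\sE)$, the class $\theta(a^*z)$ restricts to $p^\delta g^*z$ on $\{g\}\times U$ for each $g\in\Gamma_r$.

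Consider the torus $\mathbf T\subseteq\mathbf K_r$ of matrices $1+p^r(t_{kl}-1)_{k,l}$ with $|t_{kl}|=1$, and its perfectoid cover $\widetilde{\mathbf T}$ given by extracting $p$-power roots of the $t_{kl}$. A hypercover of $U$ by affinoid perfectoids trivializing $\sE$ shows that
$$
\rH^i(\widetilde{\mathbf T}\times U;b^*\sE)\approx\bigoplus_{\lambda\in\Z[1/p]^{n^2}}t^\lambda\,\rH^i(U;\sE).
$$
The pullback $\sum t^\lambda z_\lambda$ of $\theta(a^*z)$ is invariant under deck transformations. Hence $\zeta_{p^e}-1$ kills $z_\lambda$ whenever $p^e\lambda$ is not integral. Choose $e$ such that $\zeta_{p^e}-1$ divides $p^\delta$. Every $g\in\Gamma$ sufficiently close to $1$ lifts to a point of $\widetilde{\mathbf T}$ at which all $t_{kl}^{1/p^e}\equiv1$ modulo $p$. The values of $\sum t^\lambda z_\lambda$ at this point and at $1$ differ by an element killed by $p^\delta$. The required closeness of $g$ to $1$ depends on neither $z$ nor $i$.
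\end{proof}

\begin{lemma}\label{cores}
Let $P\subseteq\Gamma$ be a closed subgroup of codimension $d$, and let $U\subseteq U'$ be $\Gamma$-stable quasi-compact open subsets of $\bP$. For $j<d$, the system $\{\rH^j_{P\Gamma_r}(U',U)\}_{r\ge0}$, with corestrictions as transition maps, is negligible.
\end{lemma}

\begin{proof}
By the long exact sequence we may take $U=\emptyset$. Put $M_r=\F_p[\Gamma/P\Gamma_r]$. By Shapiro's lemma and the Hochschild-Serre spectral sequence, it suffices to treat $\{\rH^a(\Gamma;V\otimes M_r)\}_r$ for $a<d$ and $V=\mathfrak m\rH^b(U';\sE)$. Since $\delta$ is arbitrary, we may replace $V$ by $p^\delta V$. By Lemma \ref{smooth}, an open normal uniform subgroup $\Gamma'$ then acts trivially on $V$. By Hochschild-Serre for $\Gamma'\subseteq\Gamma$, it remains to see that $\{\rH^a(\Gamma';M_r)\}_r$ is pro-zero for $a<d$.

This is a standard fact from Iwasawa theory. The groups in question are finite, and by Lazard's Poincar\'e duality the colimit of their duals is $\rH^{n^2-a}(\Gamma';\LC(\Gamma/P,\F_p))$. That is a finite sum of groups $\rH^{n^2-a}(\Gamma'\cap gPg^{-1};\F_p)$. They vanish because $\Gamma'\cap gPg^{-1}$ is torsion-free of dimension $n^2-d<n^2-a$.
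\end{proof}

\subsection{Removing the rational hyperplanes}
We use tubes around rational subspaces, as in Schneider and Stuhler \cite{SS}. Let $L\subseteq\Z_p^n$ be a direct summand of rank $c$, viewed as a module of linear forms on $\bP$. Using unimodular coordinates for $x\in\bP$, put $d(x,L)=\max_{\ell\in L}|\ell(x)|$. Define
$$
\Omega_{c,e}=\{x\in\bP\ :\ d(x,L)\ge|p^e|\text{ for all }L\text{ of rank }c\}.
$$
The conditions $d(x,L)\ge|p^e|$ and $d(x,L)\le|p^e|$ only depend on $L$ modulo $p^{e+1}$. So the $\Omega_{c,e}$ are $\Gamma$-stable quasi-compact open subsets. They increase with both $c$ and $e$. We have $\Omega_{n,e}=\bP$ and $\bigcup_e\Omega_{1,e}=\Omega$.

\begin{prop}\label{Hartogs}
For $j\le n-2$, the system $\{\rH^j_\Gamma(\bP,\Omega_{1,e})\}_e$ is negligible.
\end{prop}

\begin{proof}
We prove this for all the systems $\{\rH^j_\Gamma(\bP,\Omega_{c,e})\}_e$ by descending induction on $c$, the case $c=n$ being trivial. Let $1\le c<n$, and fix $\delta$ and $U=\Omega_{c,e_0}$. By induction there is $U'=\Omega_{c+1,e'}\supseteq U$ such that $p^\delta$ kills the image of $\rH^j_\Gamma(\bP,U')\to\rH^j_\Gamma(\bP,U)$. Put $U_e=U'\cap\Omega_{c,e}$. We claim that for large $e$, the element $p^\delta$ kills the image of
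\begin{equation}\label{step}
\rH^j_\Gamma(U',U_e)\to\rH^j_\Gamma(U',U).
\end{equation}
Granting this, the exact sequence of the triple $(\bP,U',U)$ shows that $p^{2\delta}$ kills the image of $\rH^j_\Gamma(\bP,U_e)$ in $\rH^j_\Gamma(\bP,U)$, and hence that of $\rH^j_\Gamma(\bP,\Omega_{c,e})$.

Write $e=e'+r$. The space $U'$ is covered by $U_e$ and the tubes $V_L=\{x\in U':d(x,L)\le|p^e|\}$, for $L$ of rank $c$. If $x\in V_L\cap V_{L'}$, then $L\equiv L'$ modulo $p^r$. Otherwise $L'$ would contain a form $\ell+p^a\ell'$ with $\ell\in L$, with $a<r$, and with $L''=L\oplus\Z_p\ell'$ a direct summand of rank $c+1$. Then $d(x,L'')\le|p^{e-a}|<|p^{e'}|$, contradicting $x\in U'$.

Fix $L_0$ of rank $c$, with stabilizer $P\subseteq\Gamma$. Let $V$ be the union of the $V_L$ with $L\equiv L_0$ modulo $p^r$, and $V'$ the union of all the other tubes. The translates of $V$ under $\Gamma/P\Gamma_r$ are pairwise disjoint, and their union is $V\cup V'$. By excision and Shapiro's lemma, the composite
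$$
\rH^j_{P\Gamma_r}(U',U_e\cup V')\to\rH^j_{P\Gamma_r}(U',U_e)\xrightarrow{\mathrm{cor}}\rH^j_\Gamma(U',U_e)
$$
is an isomorphism. So the image of \eqref{step} is contained in the image of the corestriction $\rH^j_{P\Gamma_r}(U',U)\to\rH^j_\Gamma(U',U)$. The codimension of $P$ is $c(n-c)\ge n-1$, and the claim follows from Lemma \ref{cores}.
\end{proof}

\begin{corollary}\label{etale}
We have $\rH^j(\bP/\Gamma,\Omega/\Gamma;\F_p)=0$ for $j\le n-2$.
\end{corollary}

\begin{proof}
Let $M=\RG(\bP/\Gamma,\Omega/\Gamma;\sO^{\flat+})$. Apply Proposition \ref{Hartogs} to $\sO^\circ/p\approx\sO^{\flat+}/p^\flat$, and pass to the limit over $e$ and then over the powers of $p^\flat$. We find that $\rH^j(M)$ is almost zero for $j\le n-2$, so that $M[1/p^\flat]$ lies in degrees $\ge n-1$. Now take the fiber of $\mathrm{Frob}-1$ on each term of
$$
M\to M[1/p^\flat]\to\RG(\bP/\Gamma,\Omega/\Gamma;\sO^\flat).
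$$
By the Artin-Schreier sequences, both outer terms give the relative $\F_p$-cohomology. It is therefore a retract of a complex in degrees $\ge n-1$.
\end{proof}

\subsection{Return to characteristic $p$}

\begin{theorem}\label{Lefschetz}
For every vector bundle $\sF$ on $\mB$, the map $\rH^j(\mB;\sF)\to\rH^j(\Sn;F^0)$ is bijective for $j\le n-3$ and injective for $j=n-2$.
\end{theorem}

\begin{proof}
We will show that for $j\le n-2$, every $\varpi$, and every vector bundle $\sF$ on $\mB_{O/\varpi}$,
\begin{equation}\label{goal}
\{\rH^j(I^N\sF)\}_N\ \text{ is negligible.}
\end{equation}
This suffices. A $\kappa$-linear map is zero if its extension of scalars to $O/p$ is killed by $p^{1/2}$. So for $\sF$ on $\mB$ the systems $\{\rH^j(\mB;I^N\sF)\}_N$ are pro-zero for $j\le n-2$, and Lemma \ref{completion} applies.

Let $\sE$ be the sheaf on $\bP/\Gamma$ attached to $\sF$. For a $\Gamma$-stable quasi-compact open $U\subseteq\bP$, with preimage $X^\bullet_U$ in $X^\bullet$, put
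$$
C_N(U)=\Tot\big(I^N\bar A^\bullet\otimes^{\mathrm L}_{\bar A^\bullet}\RG(X_U^\bullet;\sE)\big).
$$
By flatness the $q$-th term is $I^N\otimes^{\mathrm L}_{\bar A}\RG(X^q_U;\sE)$, which lies in degrees $>-n$. So each cohomology group of $C_N(U)$ involves only a bounded number of values of $q$. Let $C_N(U',U)$ be the fiber of $C_N(U')\to C_N(U)$. These complexes satisfy excision, and $C_0(U)=\RG(U/\Gamma;\sE)$ by Proposition \ref{generic}.

\textit{Step 1: for fixed $e$ and $j$, the system $\{\rH^jC_N(\Omega_{1,e})\}_N$ is pro-zero.} By Proposition \ref{generic} and compactness, the function $\max_i|u_i|$ on rank one points is bounded away from $1$ over $\Omega_{1,e}$. So some power $I^{N_0}$ kills $\sE$ there. By the Artin-Rees lemma and the regularity of $\bar A$, the system $\{I^N\otimes^{\mathrm L}_{\bar A}\bar A/I^{N_0}\}_N$ is pro-zero in the derived category of $\bar A/I^{N_0}$. The claim follows.

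\textit{Step 2: for fixed $N$ and $j\le n-2$, the system $\{\rH^jC_N(\bP,\Omega_{1,e})\}_e$ is negligible.} For $N=0$ this is Proposition \ref{Hartogs}, so we need only consider the cone of $C_N\to C_0$. Let $\epsilon>0$. The rank one points of $X^0$ with all $|u_i|\le|p^\epsilon|$ form a compact set lying over $\Omega/\Gamma$. So for large $e$ they avoid the tube $V=\{x:d(x,L)\le|p^e|\text{ for some }L\text{ of rank }1\}$. Thus $X^q_V$ is covered by the $n-1$ open subsets $\{|u_i|\ge|p^\epsilon|\}$, and on the $i$-th one $u_i^N$ divides $p^{N\epsilon}$. By Mayer-Vietoris, $p^{nN\epsilon}$ kills the cohomology of $\bar A/I^N\otimes^{\mathrm L}_{\bar A}\RG(X^q_V;\sE)$, and likewise with $V\cap\Omega_{1,e}$ in place of $V$. We have $\bP=V\cup\Omega_{1,e}$. By excision, $\rH^{j-1}$ of the cone of $C_N(\bP,\Omega_{1,e})\to C_0(\bP,\Omega_{1,e})$ is then killed by $p^{cN\epsilon}$, where $c$ depends only on $n$. As $\epsilon$ was arbitrary, the claim follows.

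\textit{Step 3: for $j\le n-2$, the system $\{\rH^jC_N(\bP)\}_N$ is negligible.} Given $N$ and $\delta$, use Step 2 to find $e$ such that $p^\delta$ kills the image of $\rH^jC_N(\bP,\Omega_{1,e})\to\rH^jC_N(\bP)$. That image is the kernel of restriction to $\Omega_{1,e}$. By Step 1, it contains the image of $\rH^jC_{N'}(\bP)$ for large $N'$.

\textit{Step 4: proof of \eqref{goal}.} We use induction on $j$, for all $\varpi$ and $\sF$ at once. By the flatness in Lemma \ref{toric}, there is up to almost isomorphism a first quadrant spectral sequence
$$
E_2^{a,b}=\rH^a(I^N\sG^b)\Rightarrow\rH^{a+b}C_N(\bP).
$$
Let $\sQ$ be one of the $\sG^b$, or $\sG^0/\sF$, and let $a<j$. By the filtration in Lemma \ref{toric} and the inductive hypothesis, $\{\rH^a(I^Np^\delta\sQ)\}_N$ is negligible for every $\delta$. Hence so is $\{\rH^a(I^N\sQ)\}_N$. It follows that both of the maps
$$
\rH^j(I^N\sF)\to\rH^j(I^N\sG^0)\to\rH^jC_N(\bP)
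$$
have negligible kernel. We conclude by Step 3.
\end{proof}

\section{The stable range}

We now study the map $\pi:\mB\to\mM$ which takes a $p$-divisible group to its formal group. For an affine scheme $Z\to\mM$, put $\mB_Z=\mB\times_{\mM}Z$. The map $\Spec(\bar A)\to\mM$ is affine, and it is flat by Landweber's criterion, see \cite{Goe}. So $\RG(\mB_Z;\sO)$ is computed by the complex of flat $\sO(Z)$-modules $\sO(\Spec(\bar A^\bullet)\times_{\mM}Z)$, whose formation commutes with base-change.

\subsection{The fibers}

\begin{lemma}\label{stability}
Let $a,i,h\ge0$ and $k\ge2(a+i)+4$. If $i>0$, then $\rH^a\big(\GL_k(\Z_p);\Lambda^i((\F_p^k)^{\oplus h})\big)=0$. If $i=0$, then restriction $\rH^a(\GL_{k+1}(\Z_p);\F_p)\to\rH^a(\GL_k(\Z_p);\F_p)$ is an isomorphism.
\end{lemma}

\begin{proof}
Continuous cohomology is the colimit of the cohomology of the groups $\GL_k(\Z/p^r)$. For these we may pass to homology, since the inverse transpose carries the coefficient module to its dual. The ring $\Z/p^r$ has stable rank one, and the coefficients come from a polynomial functor of degree at most $i$. So the homology is stable in the given range by van der Kallen's theorem \cite{vdK}, see also \cite[Theorem 5.11]{RWW}. By Betley's theorem \cite{Bet}, the stable homology of general linear groups vanishes with coefficients in a polynomial functor that sends $0$ to $0$.
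\end{proof}

\begin{lemma}\label{fiber}
Let $z:\Spec(\mathbf k)\to\mM$ be a geometric point of height $h\le n$, and put $k=n-h$. Adding \'etale summands gives a map $\rB\GL_k(\Z_p)\to\mB_z$ over $\mathbf k$. It induces an isomorphism $\rH^j(\mB_z;\sO)\simeq\rH^j(\GL_k(\Z_p);\mathbf k)$ whenever $k\ge2j+4$.
\end{lemma}

\begin{proof}
Let $H$ be the formal group classified by $z$, viewed as a $p$-divisible group. An object of $\mB_z$ is an extension of an \'etale $p$-divisible group of height $k$ by $H$, and it is fpqc-locally isomorphic to $H\times(\Q_p/\Z_p)^k$. Hence $\mB_z$ is the classifying stack of $N\rtimes\GL_k(\Z_p)$, where $N$ is the affine group scheme $\Hom(\Z_p^k,T_pH)$.

By Cartier duality, $\rH^*(N;\mathbf k)$ is the colimit over $r$ of the algebras $\Ext^*(\mathbf k,\mathbf k)$ over the rings of functions on $(\Z_p^k\otimes H^\vee)[p^r]$. This is the $\Ext$-algebra of the power series ring of functions on the formal group of $\Z_p^k\otimes H^\vee$. Therefore
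$$
\rH^i(N;\mathbf k)\simeq\Lambda^i\big(\Z_p^k\otimes\Lie(H^\vee)\big).
$$
In the Hochschild-Serre spectral sequence of the semi-direct product the bottom row splits off, and the other rows vanish in total degree $j$ by Lemma \ref{stability}.
\end{proof}

\subsection{The higher direct images}
Fix $s\ge0$ with $n\ge3s+9$, and put $m=s+3$. Thus $n-m\ge2(s+1)+4$. Let $\mM^{\le m}\subseteq\mM$ be the open substack of formal groups of height at most $m$, and $\mB^{\le m}$ its preimage. Write $V^b$ for the finite group $\rH^b(\GL_{n-m}(\Z_p);\F_p)$.

\begin{prop}\label{direct}
For $b\le s$, there is an isomorphism $\mathrm R^b\pi_*\sO\simeq\sO\otimes_{\F_p}V^b$ on $\mM^{\le m}$, under which the absolute Frobenius acts as $\mathrm{Frob}\otimes1$.
\end{prop}

\begin{proof}
Let $Z=\Spec(R)$ be the spectrum of the mod $p$ Lubin-Tate ring of a height $m$ formal group over $\kappa$. It is faithfully flat over $\mM^{\le m}$, and it carries a $p$-divisible group $\mathbb H_m$ of height $m$. Adding \'etale summands to $\mathbb H_m$ gives a map $Z\times\rB\GL_{n-m}(\Z_p)\to\mB_Z$, and so a map
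$$
\iota:\RG(\mB_Z;\sO)\to R\otimes\RG(\GL_{n-m}(\Z_p);\F_p).
$$
Its fiber $D$ is represented by a bounded below complex of flat $R$-modules. By Lemmas \ref{stability} and \ref{fiber}, at each geometric point of $Z$ the map $\iota$ is an isomorphism in degrees $\le s+1$. So $D\otimes k(\mathfrak p)$ has no cohomology in degrees $\le s+1$, for every residue field $k(\mathfrak p)$. The same then holds for $D\otimes M$, for every $R$-module $M$. This follows by Noetherian induction on the support, using filtered colimits and the sequences $0\to R/\mathfrak p\to k(\mathfrak p)\to k(\mathfrak p)/(R/\mathfrak p)\to0$. Thus $\iota$ identifies the pullback of $\mathrm R^b\pi_*\sO$ to $Z$ with $R\otimes V^b$, compatibly with Frobenius.

The descent datum is now a matrix $g$ with entries in $\sO(Z\times_{\mM}Z)$. It commutes with Frobenius, so the entries of $g-1$ satisfy $x^p=x$. At a geometric point of $Z\times_{\mM}Z$, the given isomorphism of formal groups extends to an isomorphism between the two pullbacks of $\mathbb H_m$. So the two maps from $\rB\GL_{n-m}(\Z_p)$ to the fiber of $\pi$ are isomorphic, and $g=1$ at that point. The entries of $g-1$ are therefore nilpotent, and hence zero.
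\end{proof}

\subsection{The second page}
Recall that $\rH^a(\mM;\omega^{w})=\Ext^{a,2w}_{\MU_*\MU}(\MU_*,\MU_*/p)\otimes\kappa$. In particular, $\RG(\mM;\sO)=\kappa$.

\begin{theorem}\label{stable}
Let $n\ge3s+9$. For all $j\le s$ and $w\in\Z$, the product map
$$
\bigoplus_{a+b=j}\rH^a(\mM;\omega^w)\otimes_{\F_p}\rH^b(\Sn;\F_p)\to\rH^j(\Sn;\pi_{2w}(E_n)/p)
$$
is an isomorphism. Moreover $\rH^j(\Sn;\F_p)\simeq V^j$, and $\rH^j(\Sn;W)\to\rH^j(\Sn;A)$ is an isomorphism.
\end{theorem}

\begin{proof}
On flat covers, the complements of $\mM^{\le m}\subseteq\mM$ and $\mB^{\le m}\subseteq\mB$ are cut out by the regular sequence $v_1,\dots,v_m$. So the local cohomology sheaves of a vector bundle along them lie in degree $m$. Restriction to these open substacks therefore preserves the cohomology of vector bundles in degrees $\le m-2=s+1$.

In particular, $\rH^a(\mM^{\le m};\sO)$ is $\kappa$ for $a=0$ and vanishes for $0<a\le s+1$. By Proposition \ref{direct} and the Leray spectral sequence, the edge map
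$$
\rH^b(\mB;\sO)\to\rH^0(\mM^{\le m};\mathrm R^b\pi_*\sO)=\kappa\otimes V^b
$$
is an isomorphism for $b\le s$. This says that the canonical map $\sO\otimes_\kappa\RG(\mB;\sO)\to\mathrm R\pi_*\sO$ on $\mM^{\le m}$ is an isomorphism on cohomology sheaves in degrees $\le s$. Tensor it with $\omega^w$, take global sections, and apply Theorem \ref{Lefschetz}. We obtain that
\begin{equation}\label{product}
\bigoplus_{a+b=j}\rH^a(\mM;\omega^w)\otimes_\kappa\rH^b(\Sn;\bar A)\to\rH^j(\Sn;\pi_{2w}(E_n)/p)
\end{equation}
is an isomorphism for $j\le s$, and that $\rH^b(\Sn;\bar A)\simeq\kappa\otimes V^b$ compatibly with Frobenius for $b\le s$.

So Frobenius is bijective on $\rH^b(\Sn;\bar A)=\rH^b(\Sn;\kappa)\oplus\rH^b(\Sn;I)$. Every class in the second summand then comes from $\rH^b(\Sn;I^{p^r})$ for all $r$. Since $\rH^b(\Sn;I)=\varprojlim_N\rH^b(\Sn;I/I^N)$, this summand vanishes for $b\le s$. Together with \eqref{product}, that proves the first two claims. Finally, the profinite module $A/W$ is $p$-torsion-free with reduction $I$. So $\rH^b(\Sn;A/W)=0$ for $b\le s$, which proves the last claim.
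\end{proof}

The maps in Theorem \ref{stable} are equivariant for the semi-linear action of $\mathrm{Gal}(\kappa/\F_p)$. Parts (1) and (2) of the Theorem in the introduction follow by Galois descent.

\begin{remark}
The slope $1/3$ comes from this Section, and we have not tried to optimize it. We make no claim about the Chromatic Vanishing Conjecture outside of the stated range.
\end{remark}

\section{Spectral sequences and the generating hypothesis}

The goal of this Section is to prove part (3). We first show that the $K(n)$-local sphere sees the stable cohomotopy of $\rB\Sn$ in bounded filtration. We then show that this cohomotopy is rich enough to detect any given map of finite spectra.

\subsection{Comparison with spherical cochains}
For a spectrum $Z$, put $Z^{\rB\Sn}=\Tot\,\LC(\Sn^\bullet,Z)^\wedge_p$. Let $S_W$ be the finite \'etale extension of the $p$-complete sphere with $\pi_0(S_W)=W$. Put $R_n=L_{K(n)}S_W$, which as a spectrum is a sum of $n$ copies of $L_{K(n)}S$. Let $E^\bullet$ be the $K(n)$-local Amitsur complex of $R_n\to E_n$. By \cite{DH}, we have $\pi_*(E^q)=\mathrm{Cont}(\Sn^q,\pi_*(E_n))$ and $\Tot(E^\bullet)\simeq R_n$.

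The $S_W$-algebras $\LC(\Sn^q,S_W)$ are ind-\'etale. So the inclusion $\LC(\Sn^\bullet,W)\subseteq\pi_0(E^\bullet)$ lifts uniquely to a map of cosimplicial $\mathbb E_\infty$-algebras over $S_W$, see \cite[Section 7.5]{HA}. For finite $Y$, this gives a natural map
$$
\Psi:Y^{\rB\Sn}\to(Y\otimes S_W)^{\rB\Sn}\to Y\otimes R_n.
$$

\begin{prop}\label{detect}
Let $Y$ be a finite $p$-torsion spectrum, and let $i,b\in\Z$. For all sufficiently large $n$, every class in $\pi_i(Y^{\rB\Sn})$ whose image in $\pi_i((\tau_{\le b}Y)^{\rB\Sn})$ is nonzero has nonzero image under $\Psi$.
\end{prop}

\begin{proof}
Since $Y\to Y\otimes S_W$ splits, it is enough to treat the second map in the definition of $\Psi$. It is the totalization of the map of cosimplicial spectra
$$
P^\bullet=Y\otimes\LC(\Sn^\bullet,S_W)\otimes\MU^{\otimes(\bullet+1)}\to Y\otimes E^\bullet\otimes\MU^{\otimes(\bullet+1)},
$$
because bounded below spectra and $E_n$-modules are $\MU$-nilpotent complete. The rings $E^q$ are Landweber exact. So on homotopy groups, both sides are obtained by applying exact functors to the comodule $\MU_*(Y)$. For the comodule $\MU_*/p$, the Eilenberg-Zilber theorem identifies the induced map on cohomology with the product map of Theorem \ref{stable}. By Landweber's filtration theorem \cite{Lan}, $\MU_*(Y)$ is a finite extension of shifts of comodules $\MU_*/(p,v_1,\dots,v_h)$, which are in turn built from $\MU_*/p$ by finitely many cokernels of injections. So the map of Bousfield-Kan spectral sequences is an isomorphism on $E_2$ in filtrations $\le n/3-c_Y$, for a constant $c_Y$. Hence for any fixed $c$ and all large $n$, it is an isomorphism on $E_{c+2}$ in filtrations $\le c$. It follows that a class with nonzero image in $\pi_i(\Tot_cP^\bullet)$ is not killed.

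It remains to find a suitable $c$ independent of $n$. The fiber of $S\to\MU$ is $1$-connective, so for some $a$ the map $Y\to\tau_{\le b}Y$ factors through $\Tot_a(Y\otimes\MU^{\otimes(\bullet+1)})$. For $a'>|b-i|$, the map from $\Tot$ to $\Tot_{a'}$ of a cosimplicial $b$-truncated spectrum is injective on $\pi_i$. Finally, for a bicosimplicial spectrum the map from the totalization to $\Tot_{a'}\Tot_a$ factors through $\Tot_{a+a'}$ of the diagonal. So $c=a+a'$ works.
\end{proof}

\subsection{Detecting maps on classifying spaces}
In this Subsection, $f:X\to Y$ is a non-null map of finite $p$-local spectra, and $Y$ is $p$-torsion. The first Lemma is a variant of the Kan-Thurston construction.

\begin{lemma}\label{finite group}
There are a finite $p$-group $Q$ and a class $\beta\in\pi_i(X\otimes\rB Q_+)$ with $f\beta\ne0$.
\end{lemma}

\begin{proof}
Choose a finite flag complex $L$ whose suspension spectrum is $p$-locally a shift of the dual of $X$. Its right-angled Artin group has the polyhedral product $(S^1,*)^L$ as a classifying space. Let $\Pi$ be the kernel of the map to its mod $p$ abelianization, so that $\rB\Pi=(S^1,\mu_p)^L$. The pair $(S^1,\mu_p)$ retracts onto an arc $(D^1,S^0)$. By the stable splitting of polyhedral products \cite{BBCG}, $\Sigma|L|$ is a stable retract of $(D^1,S^0)^L$, and hence of $\rB\Pi$. Coevaluation thus gives a class $\beta\in\pi_i(X\otimes\rB\Pi_+)$ with $f\beta\neq0$.

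A right-angled Artin group has the same mod $p$ cohomology as its pro-$p$ completion \cite{Lor}. By Shapiro's lemma the same is true of $\Pi$. So $\rH_*(\Pi;\F_p)\to\{\rH_*(Q;\F_p)\}$ is a pro-isomorphism in each degree, where $Q$ runs over the finite $p$-group quotients of $\Pi$. By the Atiyah-Hirzebruch spectral sequence, so is $\pi_i(Y\otimes\rB\Pi_+)\to\{\pi_i(Y\otimes\rB Q_+)\}$. Hence $f\beta$ has nonzero image for some $Q$.
\end{proof}

We use the following facts from equivariant stable homotopy theory, see \cite{LMS}. Let $G$ be a finite group, acting trivially on $X$ and $Y$. For $B\subseteq G$ with normalizer $N$, the tom Dieck splitting embeds $\pi_i(X\otimes\rB(N/B)_+)$ in $\pi_i^G(X)$. The geometric fixed point map $\Phi^J$ kills this summand unless $J$ is subconjugate to $B$, and $\Phi^B$ maps it identically onto the summand of the trivial subgroup in $\pi_i^{N/B}(X)$. For $H$ normal in $G$, the map $\Phi^H:\pi_i^G\to\pi_i^{G/H}$ kills transfers from subgroups which do not contain $H$. If $G$ is a $p$-group, then $\pi_i^G(Y)\simeq\pi_i(Y^{\rB G})$ by the Segal conjecture \cite{Car}.

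\begin{prop}\label{BU}
There are a class $\alpha\in\pi_i(X^{\rB\mathrm U})$ and a finite $p$-group $G\subseteq\GL_d(\Z)$, for some $d$, such that $f\alpha$ restricts to a nonzero class on $\rB G$.
\end{prop}

\begin{proof}
Take $Q$ and $\beta$ from Lemma \ref{finite group}. We first move $\beta$ to a symmetric group. By Frucht's theorem \cite{Fru}, $Q$ is the automorphism group of a finite simple graph. Let $B$ be the $\F_p$-vector space with one coordinate $x_v$ for each vertex. Form a $B$-set by taking two copies of $\F_p$ for each vertex $v$, with $B$ acting through $x_v$, and one copy for each edge $\{v,v'\}$, with $B$ acting through $x_v+x_{v'}$. This embeds $B$ in a symmetric group $\Sigma_r$, and the image contains no transposition.

The normalizer $N$ of $B$ permutes the stabilizers of the orbits and preserves their multiplicities. It therefore permutes the vertices. It also preserves adjacency, because $v$ and $v'$ are adjacent exactly when a stabilizer of multiplicity one contains $\ker(x_v)\cap\ker(x_{v'})$. So we have a homomorphism $N/B\to Q$, which is split by the evident action of $Q$. Push $\beta$ along this section, and let $\gamma\in\pi_i^{\Sigma_r}(X)$ be the corresponding class in the tom Dieck summand of $B$. If $P$ is a Sylow $p$-subgroup of $N$, then
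\begin{equation}\label{nonzero}
\Phi^B(f\gamma|_P)\ne0\quad\text{in }\pi_i^{P/B}(Y).
\end{equation}

Put $d=r(p-1)$. The image of $\gamma$ in $\pi_i(X^{\rB\Sigma_r})$ extends along the diagonal embedding $\Sigma_r\subseteq\Sigma_d$ to a class $\gamma'\in\pi_i(X^{\rB\Sigma_d})$. Indeed, the map from $\rB\Sigma_r$ to the degree $r$ component of $\Omega^\infty S$ is stably split injective \cite{KP}, and multiplication by $p-1$ is a $p$-local equivalence from that component to the degree $d$ component. For $p=2$ we take $\gamma'$ to be the image of $\gamma$.

Let $\mathrm N\subseteq\mathrm U(d)$ be the normalizer of the diagonal torus. Define $\alpha$ on $\rB\mathrm U(d)$ by pulling $\gamma'$ back to $\rB\mathrm N$ and applying the Becker-Gottlieb transfer. It extends to $\rB\mathrm U$, since $\rB\mathrm U(d)\to\rB\mathrm U$ is stably split injective \cite{Sna}. Let $G=\mu_p^r\rtimes P$, acting on $\Z[\zeta_p]^r\simeq\Z^d$, and consider its normal subgroup $H=\mu_p^r\rtimes B$.

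The manifold $\mathrm U(d)/\mathrm N$ parametrizes the decompositions of $\mathbf C^d$ into orthogonal lines. Give it a $G$-CW structure. By the additivity of the transfer \cite[Chapter IV]{LMS},
$$
f\alpha|_{\rB G}=\sum_\sigma(-1)^{\dim\sigma}\,\mathrm{tr}_{G_\sigma}^G\big(\lambda_\sigma^*(f\gamma')\big).
$$
The sum is over the orbits of cells, and $\lambda_\sigma:G_\sigma\to\Sigma_d$ is the action of the stabilizer on the set of lines. We use the Segal conjecture to apply $\Phi^H$ to this equation. Only the cells fixed by $H$ contribute. The group $\mu_p^r$ acts on $\mathbf C^d$ through the $d$ distinct characters $ae_k\in\F_p^r$, where $a\ne0$ and the $e_k$ form the standard basis. Its eigenlines give an isolated fixed point, whose contribution is the class \eqref{nonzero}. We claim that nothing else contributes.

If $\mu_p^r$ preserves a decomposition and moves one of its lines, then the orbit of that line spans an induced representation. Its characters form an affine subspace of $\F_p^r$ of positive dimension. For $p$ odd the set $\{ae_k\}$ contains no affine line, so there is no other fixed point.

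For $p=2$ the only such affine subspaces are the pairs $\{e_k,e_l\}$. So any other $H$-fixed decomposition determines a $B$-stable partition of $\{1,\dots,r\}$ into singletons and $\nu\ge1$ pairs, and $\lambda_\sigma(\mu_2^r)$ has order $2^\nu$. The subgroup $B_0\subseteq B$ which preserves every block has order less than $2^\nu$, because $B$ contains no transposition. Hence $|\lambda_\sigma(H)|\ge2^\nu|B/B_0|>|B|$. So $\lambda_\sigma(H)$ is not subconjugate to $B$, and $\Phi^H(\lambda_\sigma^*(f\gamma))=0$.
\end{proof}

\subsection{The chromatic generating hypothesis}
Let $Z$ be a spectrum with finitely many nonzero homotopy groups, each a finite $p$-group. For a v-stack $\mathcal Y$ over $C$, write $Z^{\mathcal Y}$ for the global sections of the constant sheaf $Z$. For $\mathcal Y=\rB\Sn$ this agrees with our earlier notation. Fix an isomorphism $C\simeq\mathbf C$. For a linear algebraic group $\mathbf G$ over $C$, there is a natural equivalence
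\begin{equation}\label{comparison}
Z^{\rB\mathbf G^{\mathrm{an}}}\simeq Z^{\rB\mathbf G(\mathbf C)}.
\end{equation}
It is obtained by applying the comparison theorems between v-cohomology, analytic \'etale cohomology, algebraic \'etale cohomology and singular cohomology to the terms of the bar construction, see \cite[Sections 14 and 15]{ECD} and \cite[Theorem 3.8.1]{Hub}.

Consequently a class in $\pi_i(Z^{\rB\mathrm U(n)})$ defines a characteristic class for vector bundles of rank $n$ on v-stacks over $C$. It takes the same value on an extension of two bundles as on their direct sum. Indeed, by \eqref{comparison} the inclusion of a Levi subgroup into a parabolic subgroup induces an equivalence on $Z$-cochains of classifying stacks.

\begin{theorem}\label{GH}
Let $f:X\to Y$ be a non-null map of finite $p$-local spectra. There is an integer $i$ such that $\pi_i(L_{K(n)}f)\ne0$ for all sufficiently large $n$.
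\end{theorem}

\begin{proof}
The group $[X,Y]$ is finitely generated over $\Z_{(p)}$, so $f$ remains non-null after composing with $Y\to Y/p^r$ for some $r$. We may thus assume that $Y$ is $p$-torsion. Take $\alpha$, $i$ and $G\subseteq\GL_d(\Z)$ from Proposition \ref{BU}. The group $\pi_i(Y^{\rB G})$ is the limit of the finite groups $\pi_i((\tau_{\le b}Y)^{\rB G})$. So we can fix $Z=\tau_{\le b}Y$ such that the image $\xi\in\pi_i(Z^{\rB\mathrm U})$ of $f\alpha$ is nonzero on $\rB G$. None of these choices depend on $n$. Assume that $n>d$ and $n\ge b-i+2$.

Consider the vector bundle $\mathbb L\otimes\sO$ on $\bP/\Gamma$. The subgroup $G\subseteq\GL_d(\Z)\subseteq\Gamma$ fixes a point of $\bP$. Along the resulting map $\rB G\to\bP/\Gamma$, the bundle pulls back to the given representation of $G$ plus a trivial one. Hence $\xi(\mathbb L\otimes\sO)\ne0$. By Corollary \ref{etale}, this class remains nonzero on $\Omega/\Gamma$.

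By Remark \ref{Faltings}, there is a map $\Omega/\Gamma\to\rB\Sn$. Let $\rho:\Sn\to\GL_n(C)$ be the representation on the rational Dieudonn\'e module of the Honda formal group. By Gross and Hopkins \cite{GH}, the pullback of $\rho$ to $\Omega/\Gamma$ is the vector bundle underlying the Dieudonn\'e crystal of $\mathbb H$. Its Hodge filtration has the graded pieces $\omega_{\mathbb H}\otimes\sO$ and $\Lie(\mathbb H^\vee)\otimes\sO$, the same ones as in \eqref{HT}. So $\xi(\rho)$ pulls back to $\xi(\mathbb L\otimes\sO)$, and therefore $\xi(\rho)\neq0$ in $\pi_i(Z^{\rB\Sn})$.

The spectrum $X^{\rB\Sn}$ is the limit of the spectra $(\tau_{\le b'}(X/p^r))^{\rB\Sn}$. So pulling $\alpha$ back along $\rho$ defines a class $\alpha(\rho)\in\pi_i(X^{\rB\Sn})$, and the image of $f\alpha(\rho)$ in $\pi_i(Z^{\rB\Sn})$ is $\xi(\rho)$. For large $n$, Proposition \ref{detect} gives
$$
f\Psi(\alpha(\rho))=\Psi(f\alpha(\rho))\ne0\quad\text{in }\pi_i(Y\otimes R_n).
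$$
Since $f\otimes R_n$ is a sum of copies of $L_{K(n)}f$, this proves the Theorem.
\end{proof}

\begin{remark}
The detecting classes lie in a single degree $i$, and in bounded filtration in \eqref{DHSS}. Their construction uses the cohomology of $\Sn$ in an essential way, and we do not know whether they lift to the telescopic localization of $X$.
\end{remark}

\end{document}
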